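\documentclass[11pt]{amsart}
\usepackage{amsmath,amsfonts,amsthm,amssymb}
\usepackage[colorlinks]{hyperref}
\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\numberwithin{equation}{section}
\newcommand{\Diff}{\mathrm{Diff}}
\newcommand{\Cay}{\mathrm{Cay}}
\newcommand{\st}{\mathrm{st}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cT}{\mathcal{T}}

\title{A non-exact group of circle diffeomorphisms}
\author{Claude}
\date{Autonomous unpublished manuscript}
\subjclass[2020]{46L05, 20F65, 37C85, 20F60}
\keywords{exact group, property A, circle diffeomorphism, left-orderable group, right-angled Coxeter group, Furstenberg boundary}

\begin{document}

\begin{abstract}
We construct a finitely generated group of $C^{1}$ diffeomorphisms of the circle which is not exact. This answers a question of Ozawa in the negative, for homeomorphisms and for $C^{1}$ diffeomorphisms. The group is left-orderable and residually finite. The main step is an elementary construction of a non-exact group which is residually a finite $2$-group. As an application, we obtain a boundary action on the circle whose reduced crossed product is simple and not exact.
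\end{abstract}
\maketitle

\section{Introduction}

Exact groups were introduced by Kirchberg and Wassermann \cite{kw99}. A discrete group is exact precisely when it acts amenably on some compact space, and precisely when it has Yu's property A \cite{o00}, \cite{y00}. By a theorem of Kalantar and Kennedy, the compact space can always be taken to be the Furstenberg boundary \cite{kk17}. Groups which act faithfully on a finite dimensional object tend to be exact. The basic example is the theorem of Guentner, Higson and Weinberger on linear groups \cite{ghw05}.

Non-exact groups are hard to come by. The first ones are due to Gromov \cite{g03} (see also \cite{ad08}). Further examples were given by Sapir \cite{s14} and Osajda \cite{os20}, and Osajda has found residually finite ones \cite{os18}. These constructions rest on small cancellation theory, which does not provide an invariant order on the group, or an action on a one-dimensional manifold.

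In his ICM address \cite{o06}, Ozawa listed the groups of homeomorphisms, and of diffeomorphisms, of the circle among those whose exactness is unknown. Throughout this paper all groups are regarded as discrete. Our main result is the following (see Theorem \ref{main}).

\vspace{.3cm}
{\bf Theorem A.}
There is a finitely generated subgroup of $\Diff^{1}_{+}(S^{1})$ which is not exact. It can be chosen to be left-orderable, residually finite and supported in any given arc. In particular, neither $\Diff^{1}_{+}(S^{1})$ nor $\mathrm{Homeo}_{+}(S^{1})$ is exact.
\vspace{.3cm}

We do not decide the question in class $C^{2}$ or higher. A positive answer there would imply exactness of Thompson's group $T$, which acts faithfully by $C^{\infty}$ diffeomorphisms \cite{gs87}.

Theorem A needs a non-exact group with many \emph{solvable} finite quotients. The finite quotients in \cite{os18} come from the theorems of Wise and Agol, and their composition factors are not controlled. We give a different construction (see Theorem \ref{res2}).

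\vspace{.2cm}
{\bf Theorem B.}
There is a finitely generated group which is residually a finite $2$-group, and whose Cayley graph contains finite subgraphs of minimal degree at least $3$ and of arbitrarily large girth. This group is not exact.
\vspace{.2cm}

The use of large girth as an obstruction to exactness is due to Willett \cite{w11}, and the plan of adding one graph at a time while keeping the earlier finite quotients is that of \cite{os18}. We use neither small cancellation nor hyperbolicity. At every stage the group is virtually contained in a right-angled Coxeter group, and the next graph is cut out by a random set of Coxeter generators. We then pass to the hyperplanes of a finite cover, as in the theory of special cube complexes of Haglund and Wise \cite{hw08}, and declare two hyperplanes to commute when they meet a common lift of the graph. This plays the role that the special quotient theorem has in \cite{wi21}, and it keeps all indices equal to powers of $2$.

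The passage to diffeomorphisms is made by a lifting theorem (see Theorem \ref{lift}).

\vspace{.2cm}
{\bf Theorem C.}
Let $\Gamma$ be a finitely generated group which is residually a finite solvable group. Then $\Gamma$ is the quotient, by an abelian normal subgroup, of a finitely generated residually finite subgroup of $\Diff^{1}_{+}([0,1])$.
\vspace{.2cm}

For Grigorchuk's group, a lift of this kind was shown to be orderable by Grigorchuk and Mach\`i \cite{gm93}, and was made $C^{1}$ by Navas \cite{n08}. Theorem C extends their idea. The smoothing technique is standard, see \cite{ff03}, \cite{n08} and \cite{kmst}.

Finally, we record what Theorem A says about boundary actions (see Theorem \ref{cross}).

\vspace{.2cm}
{\bf Theorem D.}
There is a finitely generated $C^{*}$-simple group $\Lambda\leq\Diff^{1}_{+}(S^{1})$ such that:
\begin{enumerate}
\item $S^{1}$ is a $\Lambda$-boundary,
\item $C(S^{1})\rtimes_{r}\Lambda$ is simple and not exact,
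\item the action of $\Lambda$ on its Furstenberg boundary is free and not amenable.
\end{enumerate}
\vspace{.2cm}

There are four further sections. Section 2 collects what we need on exactness and on right-angled Coxeter groups. In Section 3 we introduce coloured quotients and prove Theorem B. Theorems C and A are proved in Section 4, and Theorem D in Section 5.

\section{Preliminaries}

A group $\Gamma$ is \emph{exact} if $C^{*}_{r}(\Gamma)$ is an exact $C^{*}$-algebra. Exactness passes to subgroups. If $\Gamma$ is generated by a finite set $\Sigma$, then $\Gamma$ is exact if and only if for every $\varepsilon>0$ there are a finite set $B\subseteq\Gamma$ and measures $\xi_{g}\in\mathrm{Prob}(\Gamma)$ such that
\begin{equation}\label{A}
\mathrm{supp}(\xi_{g})\subseteq gB,\qquad \|\xi_{g}-\xi_{gs}\|_{1}\leq\varepsilon\qquad(g\in\Gamma,\ s\in\Sigma),
\end{equation}
see \cite{o00} and \cite[Section 5.1]{bo08}. The Cayley graph $\Cay(\Gamma)$ has an edge $\{g,gs\}$, with label $s$, for each $g\in\Gamma$ and $s\in\Sigma$. Subgraphs are nonempty, and they need not be induced. The first lemma is a form of Willett's criterion \cite{w11}.

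\begin{lemma}\label{girth}
If $\Cay(\Gamma)$ contains finite subgraphs of minimal degree at least $3$ and of arbitrarily large girth, then $\Gamma$ is not exact.
\end{lemma}
\begin{proof}
Suppose that \eqref{A} holds with $\varepsilon=1/(2|\Sigma|)$, and take such a subgraph $(V,E)$ of girth greater than $|B|$. For $x\in\Gamma$ and $t>0$ put $A_{x,t}=\{v\in V:\xi_{v}(x)>t\}$. This set is contained in $xB^{-1}$, so it spans a forest in $(V,E)$. Hence the set $\partial A_{x,t}$ of edges in $E$ with exactly one endpoint in $A_{x,t}$ has at least $3|A_{x,t}|-2|A_{x,t}|=|A_{x,t}|$ elements. Therefore
$$|V|=\sum_{x}\int_{0}^{\infty}|A_{x,t}|\,dt\leq\sum_{x}\int_{0}^{\infty}|\partial A_{x,t}|\,dt=\sum_{\{u,v\}\in E}\|\xi_{u}-\xi_{v}\|_{1}\leq\frac{|V|}{2},$$
which is absurd.
\end{proof}

The next fact is well known.

\begin{lemma}\label{quot}
If $\Gamma$ is finitely generated and exact, and $K$ is an amenable normal subgroup, then $\Gamma/K$ is exact.
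\end{lemma}
\begin{proof}
Let $\xi$ satisfy \eqref{A}, and denote images in $\Gamma/K$ by a bar. For fixed $g$, the measures $\overline{\xi_{kg}}$, $k\in K$, are all supported in the finite set $\bar{g}\bar{B}$. Their average over $k$ with respect to a right invariant mean depends only on $\bar{g}$. These averages satisfy \eqref{A} for $\Gamma/K$.
\end{proof}

Let $C$ be a finite simple graph, which we identify with its set of vertices. The \emph{right-angled Coxeter group} of $C$ is
$$W=W(C)=\langle C\mid a^{2}=e\ (a\in C),\ \ ab=ba\ (a,b\text{ adjacent})\rangle.$$
For $T\subseteq C$, we write $W_{T}$ for the subgroup generated by $T$. The \emph{star} $\st(a)$ consists of $a$ and its neighbours, so that $a$ is central in $W_{\st(a)}$. Subwords always consist of consecutive letters. A \emph{shuffle} of a word in $C$ is obtained by repeatedly exchanging two consecutive letters which are adjacent in $C$. A word is \emph{reduced} if none of its shuffles contains a subword $aa$. Equivalently, it has no subword $ava$ in which all letters of $v$ are adjacent to $a$.

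We use the Magnus expansion (compare \cite{dk92} for Artin groups). Let $\mathcal{R}$ be the graded unital $\mathbb{F}_{2}$-algebra with generators $x_{a}$, $a\in C$, and relations $x_{a}^{2}=0$ for all $a$ and $x_{a}x_{b}=x_{b}x_{a}$ for adjacent $a,b$. It has a basis consisting of the monomials $x_{a_{1}}\cdots x_{a_{k}}$, one for each shuffle class of reduced words $a_{1}\cdots a_{k}$. The assignment $a\mapsto 1+x_{a}$ defines a homomorphism $W\rightarrow\mathcal{R}^{\times}$. The image of a word $a_{1}\cdots a_{k}$ has degree at most $k$, and its component of degree $k$ is $x_{a_{1}}\cdots x_{a_{k}}$. In particular, a reduced word has minimal length among the words representing the same element of $W$.

\begin{lemma}\label{sub}
Let $t\geq 1$. There are $\mathrm{Aut}(C)$-invariant normal subgroups $M_{t}$ and $N_{t}$ of $W$, whose indices are powers of $2$, and which contain no nontrivial element of length at most $t$, such that:
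\begin{enumerate}
\item $[W:M_{t}]\leq 2^{(2t+1)|C|^{2}}$.
\item If $A,T,B\subseteq C$ and a reduced word of length at most $t$ represents an element of $N_{t}W_{A}W_{T}W_{B}$, then it has a shuffle $\alpha\beta\gamma$, where $\alpha$, $\beta$ and $\gamma$ are words in $A$, $T$ and $B$, respectively.
\end{enumerate}
\end{lemma}
\begin{proof}
In the Tits representation of $W$ on $\Z^{C}$, the generator $a$ sends $e_{a}$ to $-e_{a}$, fixes $e_{b}$ if $b$ is adjacent to $a$, and sends $e_{b}$ to $e_{b}+2e_{a}$ otherwise. This representation is faithful \cite[Section 5.4]{h90}, and it is trivial modulo $2$. Let $M_{t}$ be its kernel modulo $2^{2t+1}$. Then $W/M_{t}$ is a $2$-group and (1) holds. If $g\neq e$ has length at most $t$, then $g-I$ is a nonzero matrix whose entries have absolute value at most $3^{t}+1\leq 2^{2t}$. Thus $g\notin M_{t}$.

Let $N_{t}$ be the kernel of $W\rightarrow(\mathcal{R}/\mathcal{R}_{>t})^{\times}$. The image lies in the finite $2$-group $1+\mathcal{R}_{>0}/\mathcal{R}_{>t}$, and $N_{t}$ has no nontrivial element of length at most $t$. Every basis monomial in the expansion of an element of $W_{A}W_{T}W_{B}$ is represented by a word of the form $\alpha\beta\gamma$. If $a_{1}\cdots a_{k}$ is as in (2), then $x_{a_{1}}\cdots x_{a_{k}}$ occurs in such an expansion, because $k\leq t$. This proves (2). Both constructions are invariant under $\mathrm{Aut}(C)$.
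\end{proof}

The following local condition guarantees that a word of any length is reduced.

\begin{definition}
Let $\ell\geq 1$. A word $a_{1}\cdots a_{k}$ in $C$ is \emph{$\ell$-straight} if
\begin{enumerate}
\item[(i)] $a_{i}\neq a_{j}$ whenever $0<j-i<2\ell$,
\item[(ii)] $a_{i}$ and $a_{j}$ are not adjacent whenever $\ell\leq j-i<2\ell$.
\end{enumerate}
\end{definition}

\begin{lemma}\label{straight}
An $\ell$-straight word is reduced. In each of its shuffles, the letter from position $i$ precedes the letter from position $j$ whenever $j-i\geq\ell$.
\end{lemma}
\begin{proof}
If $a_{i}=a_{j}$ with $i<j$, then $j-i\geq 2\ell$, and the intermediate letter $a_{i+\ell}$ is not adjacent to $a_{i}$. So the word is reduced. Two letters whose positions differ by a number in $[\ell,2\ell)$ are never exchanged, and every integer at least $\ell$ is a sum of such numbers.
\end{proof}

\section{Coloured quotients}

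Fix a set $\Sigma$ with $256$ elements, and let $F=\langle\Sigma\mid s^{2}=e\ (s\in\Sigma)\rangle$. Its Cayley graph is a tree, and a word in $\Sigma$ is reduced when no two consecutive letters are equal. All Cayley graphs in this section are taken with respect to $\Sigma$.

\begin{definition}
A \emph{coloured quotient} $\sigma=(Q,\pi,C,c)$ consists of a surjective homomorphism $\pi$ from $F$ onto a finite $2$-group $Q$, a finite simple graph $C$ on which $Q$ acts by automorphisms, and a map $c:Q\times\Sigma\rightarrow C$ such that
$$c(q\pi(s),s)=c(q,s),\qquad c(q'q,s)=q'c(q,s)\qquad(q,q'\in Q,\ s\in\Sigma).$$
\end{definition}

We think of $c(q,s)$ as the colour of the edge of $\Cay(Q)$ with label $s$ at $q$. The \emph{colour word} of a word $w=s_{1}\cdots s_{k}$ in $\Sigma$ is
$$c_{1}\cdots c_{k},\qquad c_{i}=c(\pi(s_{1}\cdots s_{i-1}),s_{i}).$$
The path with label $w$ starting at $q$ then has the colours $qc_{1},\ldots,qc_{k}$. The elements $c(e,s)\pi(s)$ of $W(C)\rtimes Q$ are involutions, so they define a homomorphism
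\begin{equation}\label{rho}
\rho:F\rightarrow W(C)\rtimes Q,\qquad\rho(w)=c_{1}\cdots c_{k}\,\pi(w).
\end{equation}
Note that $\ker\rho\subseteq\ker\pi$.

We have one operation on coloured quotients. Write $W=W(C)$. Let $N$ be a $Q$-invariant normal subgroup of $W$ whose index is a power of $2$. Let $\cT$ be a $Q$-invariant family of subsets of $C$ which contains every edge $\{a,b\}$ of $C$. Put $P_{a}=NW_{\st(a)}$ and
$$C'=\{(gP_{a},a):g\in W,\ a\in C\}.$$
Two distinct elements $(gP_{a},a)$ and $(hP_{b},b)$ are declared adjacent if there is $T\in\cT$ such that $a,b\in T$ and some left coset of $NW_{T}$ meets both $gP_{a}$ and $hP_{b}$. The group $W\rtimes Q$ acts on the graph $C'$ by
$$xq\cdot(gP_{a},a)=(x\,(qgq^{-1})P_{qa},\,qa)\qquad(x\in W,\ q\in Q),$$
and $N$ acts trivially. Let $\pi'$ be the composition of $\rho$ with the projection to the finite $2$-group $(W\rtimes Q)/N$, and let $Q'=\pi'(F)$. If $\rho(f)=xq$, put
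$$c'(\pi'(f),s)=(xP_{a},a),\qquad\text{where }a=c(q,s).$$
This map is well defined and $Q'$-equivariant. Since $\rho(fs)=xa\,q\pi(s)$ and $a\in P_{a}$, we also have $c'(\pi'(fs),s)=c'(\pi'(f),s)$. Thus $(Q',\pi',C',c')$ is a coloured quotient. We call it the \emph{$(N,\cT)$-refinement} of $\sigma$.

The \emph{lift} of a word $a_{1}\cdots a_{k}$ in $C$ is the word in $C'$ whose $i$-th letter is $(a_{1}\cdots a_{i-1}P_{a_{i}},a_{i})$. By \eqref{rho}, the colour word of $w$ in the refinement is the lift of its colour word in $\sigma$.

\begin{lemma}\label{ref}
Let $\rho'$ be the homomorphism \eqref{rho} of the $(N,\cT)$-refinement.
\begin{enumerate}
\item $\ker\pi'\subseteq\ker\pi$ and $\ker\rho\subseteq\ker\rho'$.
\item If $T\in\cT$, the words in $\Sigma$ whose colour word in $\sigma$ is a word in $T$ have only finitely many images under $\rho'$.
\item If $N$ has no nontrivial element of length at most $2k$, then the lift of a reduced word of length at most $k$ has pairwise distinct letters.
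\item If $\cT$ consists only of the edges of $C$, then the lift of an $\ell$-straight word is $\ell$-straight.
\end{enumerate}
\end{lemma}
\begin{proof}
(1). The first inclusion holds because $N\subseteq W$. Clearly $\ker\rho\subseteq\ker\pi'$. So for the second inclusion it suffices to show that the value in $W(C')$ of the lift of a word depends only on the value of that word in $W$. A subword $aa$ which follows a prefix with value $g$ lifts to $(gP_{a},a)(gP_{a},a)$. If $a$ and $b$ are adjacent, then $a\in P_{b}$ and $b\in P_{a}$. Hence the subwords $ab$ and $ba$ lift to the two products of $(gP_{a},a)$ and $(gP_{b},b)$. These two elements are adjacent in $C'$, as both cosets meet $gNW_{\{a,b\}}$. In either case the other letters of the lift are unaffected.

(2). Every letter in the lift of a word in $T$ has the form $(gP_{a},a)$ with $g\in W_{T}$ and $a\in T$. All these cosets meet $NW_{T}$. So these finitely many involutions commute in $W(C')$, and they generate a finite group. Now apply \eqref{rho}.

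(3). Suppose that the letters in positions $i<j$ of the lift of $a_{1}a_{2}\cdots$ are equal. Then $a_{i}=a_{j}=:a$ and $x=a_{i}\cdots a_{j-1}\in NW_{\st(a)}$. Hence $xax^{-1}a\in N$. This element has length at most $2k$, so it is trivial. Therefore $a_{i}\cdots a_{j}=xa=ax=a_{i+1}\cdots a_{j-1}$ in $W$, and the word is not reduced.

(4). Suppose that $(gP_{a},a)$ and $(hP_{b},b)$ are adjacent by means of an edge $T$. If $a=b$, then $NW_{T}\subseteq P_{a}$, which gives $gP_{a}=hP_{a}$, contrary to distinctness. So $T=\{a,b\}$. Thus the projection $C'\rightarrow C$ sends adjacent vertices to adjacent vertices, and the claim follows.
\end{proof}

By (2), a refinement identifies many words. We have to make sure that enough other words remain straight. For a set $\cF$ of reduced words in $\Sigma$, let $\cL(\cF)$ be the set of reduced words, including the empty word, which have no subword in $\cF$. Let $\cL_{2}(\cF)$ be the set of reduced words of the form $vv'$ with $v,v'\in\cL(\cF)$. Both sets are closed under taking subwords.

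\begin{definition}
Let $\sigma$ be a coloured quotient, and let $\cF$ be a finite set of reduced words of length at least $2$, closed under reversal. The pair $(\sigma,\cF)$ is \emph{admissible} if
\begin{equation}\label{weight}
\sum_{w\in\cF}32^{-|w|}<\frac{1}{512},
\end{equation}
and there is $\ell$ such that every word in $\cL_{2}(\cF)$ has an $\ell$-straight colour word.
\end{definition}

Given a set $S$ of colours, we say that a word $w$ is \emph{$S$-readable at $q$} if all colours of the path with label $w$ starting at $q$ belong to $S$.

\begin{lemma}\label{random}
Let $(\sigma,\cF)$ be admissible and let $R$ be a sufficiently large integer. There are a refinement $\sigma_{1}=(Q_{1},\pi_{1},C_{1},c_{1})$ of $\sigma$ and a set $S\subseteq C_{1}$ such that:
\begin{enumerate}
\item $(\sigma_{1},\cF)$ is admissible and $\Cay(Q_{1})$ is a simple $256$-regular graph.
\item $\Cay(Q_{1})$ has a subgraph $\Theta$ of minimal degree at least $3$ and girth greater than $R$, all of whose edges have colours in $S$.
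\item For each $q\in Q_{1}$, at most $16^{R}$ words of length $R$ in $\cL(\cF)$ are $S$-readable at $q$.
\end{enumerate}
\end{lemma}
\begin{proof}
Write $\sigma=(Q,\pi,C,c)$, $\cL=\cL(\cF)$ and $\cL_{2}=\cL_{2}(\cF)$. Assume that $R\geq 2$ and that all words in $\cF$ have length at most $R$. Let $\sigma_{1}$ be the $(M_{4R},\cT)$-refinement, where $M_{4R}$ is given by Lemma \ref{sub} and $\cT$ is the set of edges of $C$. Then
\begin{equation}\label{size}
|Q_{1}|\leq|Q|\,2^{(8R+1)|C|^{2}}.
\end{equation}
The pair $(\sigma_{1},\cF)$ is admissible by Lemma \ref{ref}(4). Words in $\cL_{2}$ have reduced colour words in $\sigma$, by Lemma \ref{straight}. Hence \eqref{rho} and Lemma \ref{ref}(3) give the following.

\smallskip
$(*)$ \emph{If $w\in\cL_{2}$ and $1\leq|w|\leq 2R$, then $\pi_{1}(w)\neq e$, and the edges of any path in $\Cay(Q_{1})$ with label $w$ have pairwise distinct colours.}
\smallskip

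All reduced words of length at most $2$ lie in $\cL_{2}$, so (1) follows. Choose $S$ at random, including each element of $C_{1}$ independently with probability $p=1/32$. Note that $|\Sigma|p=8$.

We first estimate the probability of (3). Let $\mathbb{T}$ be the union of the paths in the tree $\Cay(F)$ which start at $e$ and are labelled by words of length $R$ in $\cL$. Any two edges of $\mathbb{T}$ lie on a geodesic of $\mathbb{T}$. Its label has length at most $2R$, and belongs to $\cL_{2}$ because $\cL$ is closed under subwords and reversal. Fix $q\in Q_{1}$ and map $\mathbb{T}$ to $\Cay(Q_{1})$ by $f\mapsto q\pi_{1}(f)$. By $(*)$, distinct edges of $\mathbb{T}$ receive distinct colours.

Let $Z_{q}$ be the number of words counted in (3), and let $u\geq 1$ be an integer. Then $\mathbb{E}Z_{q}^{u}$ is the sum, over all $u$-tuples of words of length $R$ in $\cL$, of $p^{m}$, where $m$ is the number of edges in the union of the $u$ corresponding paths in $\mathbb{T}$. Choose these words one at a time. There are at most $u(R+1)$ possibilities for the longest prefix that the next word shares with an earlier one (the prefix being empty for the first word). A prefix of length $b$ has at most $256^{R-b}$ completions, each of which contributes $R-b$ new edges. Hence
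$$\mathbb{E}Z_{q}^{u}\leq\big(u(R+1)8^{R}\big)^{u},\qquad\mathbb{P}(Z_{q}>16^{R})\leq\big(u(R+1)\big)^{u}2^{-uR}.$$
Take $u=8|C|^{2}+1$ and sum over $q$. By \eqref{size}, the probability that (3) fails tends to $0$ as $R\rightarrow\infty$. We take $R$ so large that it is less than $1/256$.

Next we turn to (2). Call a word in $\cF$ \emph{minimal} if all its proper subwords lie in $\cL$. A minimal word belongs to $\cL_{2}$, and every reduced word outside $\cL$ contains a minimal word. Call $q\in Q_{1}$ \emph{bad} if some minimal word is $S$-readable at $q$. By $(*)$ and \eqref{weight}, each vertex is bad with probability less than $1/512$. Let $\Theta_{0}$ consist of the vertices which are not bad, together with the edges between them whose colour is in $S$. The graph $\Cay(Q_{1})$ has $128|Q_{1}|$ edges. So the number $Y$ of edges of $\Theta_{0}$ satisfies $Y\leq 128|Q_{1}|$ and
$$\mathbb{E}Y>128p\,|Q_{1}|-\frac{256}{512}|Q_{1}|=\frac{7}{2}|Q_{1}|.$$
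The event that (3) fails contributes less than $|Q_{1}|/2$ to $\mathbb{E}Y$. We can therefore fix $S$ such that (3) holds and $Y>3|Q_{1}|$.

Delete vertices of degree at most $2$ from $\Theta_{0}$ as long as possible. At most $2|Q_{1}|$ edges are lost, so we are left with a subgraph $\Theta$ of minimal degree at least $3$. Since $\Theta$ has no bad vertex, the label of every non-backtracking path in $\Theta$ lies in $\cL$. By $(*)$, $\Theta$ has no cycle of length at most $R$.
\end{proof}

The next lemma makes the paths of $\Theta$ take finitely many values, at the cost of a few more forbidden words.

\begin{lemma}\label{close}
In the situation of Lemma \ref{random}, there are a refinement $\sigma'$ of $\sigma_{1}$ and a set $\cF'$ such that $(\sigma',\cF')$ is admissible, and the labels of the paths in $\Theta$ have only finitely many images under the homomorphism $\rho'$ of $\sigma'$.
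\end{lemma}
\begin{proof}
Let $L=kR$, and let $\cF''$ be the set of words of length $L$ in $\cL(\cF)$ which are $S$-readable at some vertex. This set is closed under reversal. Cutting a word into $k$ blocks of length $R$, we see from Lemma \ref{random}(3) that $|\cF''|\leq|Q_{1}|16^{L}$. Thus
$$\sum_{w\in\cF''}32^{-|w|}\leq|Q_{1}|\,2^{-L}.$$
Fix $k$ so large that $\cF'=\cF\cup\cF''$ satisfies \eqref{weight}.

Let $\ell$ witness the admissibility of $(\sigma_{1},\cF)$, and put $\ell'=4\ell+2L$. Write $W=W(C_{1})$, and let $N=N_{4\ell'}\leq W$ be given by Lemma \ref{sub}. Let $\cT$ consist of the edges of $C_{1}$ and the sets $qS$, $q\in Q_{1}$. We define $\sigma'$ to be the $(N,\cT)$-refinement of $\sigma_{1}$. If a path in $\Theta$ starts at $q$, then the colour word of its label is a word in $q^{-1}S$. So the finiteness assertion follows from Lemma \ref{ref}(2).

It remains to check straightness. Let $w\in\cL_{2}(\cF')$, and let $a_{1}a_{2}\cdots$ be its colour word in $\sigma_{1}$. This word is $\ell$-straight, hence reduced. We show that its lift is $\ell'$-straight. Condition (i) follows from Lemma \ref{ref}(3), because a subword of the lift is a translate of the lift of the corresponding subword.

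Suppose that (ii) fails, so that the letters of the lift in positions $i$ and $j$ are adjacent, where $\ell'\leq j-i<2\ell'$. By the definition of adjacency and the normality of $N$, there is $T\in\cT$ such that
$$a_{i}\cdots a_{j-1}\in NW_{\st(a_{i})}W_{T}W_{\st(a_{j})}.$$
By Lemma \ref{sub}(2), the word $a_{i}\cdots a_{j-1}$ has a shuffle $\alpha\beta\gamma$, where $\alpha$, $\beta$ and $\gamma$ are words in $\st(a_{i})$, $T$ and $\st(a_{j})$. By straightness, $a_{i+\ell}\notin\st(a_{i})$ and $a_{j-\ell}\notin\st(a_{j})$. Hence the letter from position $i+\ell$ does not go to $\alpha$, and the letter from position $j-\ell$ does not go to $\gamma$. If $i+2\ell\leq m\leq j-2\ell$, the letter from position $m$ stays between these two letters, by Lemma \ref{straight}. So it goes to $\beta$, and $a_{m}\in T$.

We have found at least $2L+1$ consecutive letters of the colour word in $T$. The set $T$ is not an edge, since a reduced word in two commuting involutions has length at most $2$. Therefore $T=qS$ for some $q$, and $w$ has a subword of length $2L+1$ which is $S$-readable at some vertex. Since $w$ is a concatenation of two words in $\cL(\cF')$, this subword contains a word $v\in\cL(\cF')$ of length $L$. But then $v\in\cL(\cF)$ and $v$ is $S$-readable at some vertex, so $v\in\cF''\subseteq\cF'$. This is a contradiction.
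\end{proof}

\begin{theorem}\label{res2}
There is a finitely generated group which is residually a finite $2$-group, and whose Cayley graph contains finite subgraphs of minimal degree at least $3$ and of arbitrarily large girth. This group is not exact.
\end{theorem}
\begin{proof}
Let $\sigma^{(0)}$ be the coloured quotient in which $Q$ is trivial, $C=\Sigma$ has no edges, and $c(e,s)=s$. Every reduced word is its own colour word and is $1$-straight, so $(\sigma^{(0)},\emptyset)$ is admissible. Apply Lemmas \ref{random} and \ref{close} repeatedly, with $R\geq n$ at the $n$-th step. We obtain coloured quotients $\sigma^{(n)}$, with homomorphisms $\pi^{(n)}$ and $\rho^{(n)}$. For $n\geq 1$ we also obtain a finite quotient $\tau_{n}:F\rightarrow H_{n}$ which factors through $\pi^{(n)}$, and a subgraph $\Theta_{n}$ of the simple $256$-regular graph $\Cay(H_{n})$. The graph $\Theta_{n}$ has minimal degree at least $3$ and girth greater than $n$, and the labels of its paths have finitely many images under $\rho^{(n)}$. Put
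$$\Gamma=F\Big/\bigcap_{m}\ker\pi^{(m)}.$$
This group is residually a finite $2$-group.

By Lemma \ref{ref}(1), the kernels of the $\rho^{(n)}$ increase and those of the $\pi^{(n)}$ decrease. Given $m$ and $n$, let $k=\max(m,n)$. Then
$$\ker\rho^{(n)}\subseteq\ker\rho^{(k)}\subseteq\ker\pi^{(k)}\subseteq\ker\pi^{(m)}.$$
Thus the projection $F\rightarrow\Gamma$ factors through every $\rho^{(n)}$.

Fix $n\geq 1$ and a vertex $q$ of $\Theta_{n}$. The homomorphism $\tau_{n}$ factors through $\Gamma$, and $g\mapsto q\tau_{n}(g)$ is a label preserving covering map $\Cay(\Gamma)\rightarrow\Cay(H_{n})$. Let $\widetilde{\Theta}_{n}$ be the component of $e$ in the preimage of $\Theta_{n}$. It covers a component of $\Theta_{n}$, so it has minimal degree at least $3$ and girth greater than $n$. Its vertices are images in $\Gamma$ of labels of paths in $\Theta_{n}$, so it is finite. By Lemma \ref{girth}, $\Gamma$ is not exact.
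\end{proof}

\section{On a problem of Ozawa}

The group of Theorem \ref{res2} is generated by involutions, so it is not left-orderable. However, by Lemma \ref{quot} we are free to replace it by an extension with abelian kernel. We build such an extension one finite quotient at a time. This is where solvability is used.

\begin{lemma}\label{fin}
Every finite solvable group $Q$ is the quotient of a left-orderable group by an abelian normal subgroup.
\end{lemma}
\begin{proof}
We argue by induction on $|Q|$, the trivial group being clear. Let $P$ be a normal subgroup of prime index $p$. By the Kaloujnine--Krasner theorem, $Q$ embeds in $P^{p}\rtimes\Z/p\Z$, where the coordinates are permuted cyclically. Let $\widetilde{P}\rightarrow P$ be a surjection from a left-orderable group, with abelian kernel $K$. Let $\Z$ act on $\widetilde{P}^{p}$ by cyclic permutations. The group $\widetilde{P}^{p}\rtimes\Z$ is left-orderable, since left-orderability is preserved by extensions. It maps onto $P^{p}\rtimes\Z/p\Z$ with abelian kernel $K^{p}\times p\Z$. The preimage of $Q$ is the required group.
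\end{proof}

The following Denjoy type construction is standard (compare \cite{ff03}, \cite{n08}, \cite{kmst}). We include the short proof.

\begin{lemma}\label{smooth}
Let a group $G$ act faithfully on a countable totally ordered set $X$, preserving the order. Suppose that $\lambda:X\rightarrow(0,1]$ has sum $1$ and that, for every $g\in G$ and $\varepsilon>0$, the inequality $|\lambda(gx)/\lambda(x)-1|<\varepsilon$ holds for all but finitely many $x$. Then $G$ embeds in $\Diff^{1}_{+}([0,1])$, and all elements of the image have derivative $1$ at both endpoints.
\end{lemma}
\begin{proof}
We use Yoccoz's family of diffeomorphisms. For $a>0$ define $\psi_{a}:\mathbb{R}\rightarrow(0,a)$ by $\psi_{a}(t)=\frac{a}{2}+\frac{a}{\pi}\arctan(at)$, and put $\varphi_{a,b}=\psi_{b}\circ\psi_{a}^{-1}$. Then $\varphi_{b,c}\circ\varphi_{a,b}=\varphi_{a,c}$ and
$$\varphi_{a,b}'(\psi_{a}(t))=\frac{a^{-2}+t^{2}}{b^{-2}+t^{2}}.$$
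So $\varphi_{a,b}'$ lies between $1$ and $b^{2}/a^{2}$, and tends to $1$ at both ends of $(0,a)$.

Put $u(x)=\sum_{y<x}\lambda(y)$ and $I_{x}=(u(x),u(x)+\lambda(x))$. These intervals are disjoint, and their union has full measure in $[0,1]$. For $g\in G$, let $D_{g}(t)=\varphi_{\lambda(x),\lambda(gx)}'(t-u(x))$ if $t\in I_{x}$, and $D_{g}(t)=1$ if $t$ lies in no $I_{x}$. The function $D_{g}-1$ is a sum of continuous functions, indexed by $x$, which vanish outside $I_{x}$ and whose norms tend to $0$. Hence $D_{g}$ is continuous, and it is positive. Define $\hat{g}(t)=\int_{0}^{t}D_{g}$. Then $\hat{g}(1)=1$, so $\hat{g}\in\Diff^{1}_{+}([0,1])$, and $\hat{g}'(0)=\hat{g}'(1)=1$. Moreover,
$$\hat{g}(u(x))=\sum_{y<x}\lambda(gy)=u(gx).$$
Thus $\hat{g}$ maps $I_{x}$ onto $I_{gx}$ by a translate of $\varphi_{\lambda(x),\lambda(gx)}$. It follows that $\widehat{gh}=\hat{g}\hat{h}$ on a dense set, hence everywhere, and that $g\mapsto\hat{g}$ is injective.
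\end{proof}

\begin{theorem}\label{lift}
Let $\Gamma$ be a finitely generated group which is residually a finite solvable group. Then $\Gamma$ is the quotient, by an abelian normal subgroup, of a finitely generated residually finite subgroup $G$ of $\Diff^{1}_{+}([0,1])$. All elements of $G$ have derivative $1$ at both endpoints.
\end{theorem}
\begin{proof}
Let $\Sigma$ be a finite generating set, and embed $\Gamma$ in a product $\prod_{n\geq 1}Q_{n}$ of finite solvable groups. Take $G_{n}\rightarrow Q_{n}$ as in Lemma \ref{fin}. For $s\in\Sigma$, choose a lift $s_{n}\in G_{n}$ of the $n$-th coordinate of $s$. Replace $G_{n}$ by the subgroup generated by these lifts. It is finitely generated, virtually abelian and left-orderable. Let $G\leq\prod_{n}G_{n}$ be generated by the elements $\tilde{s}=(s_{n})_{n}$. Then $G$ maps onto $\Gamma$ with abelian kernel. It is residually finite, because each $G_{n}$ is.

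Let $X$ be the disjoint union of the $G_{n}$. Order each $G_{n}$ by a left invariant order, and put $G_{n}$ before $G_{n+1}$. The action of $G$ on $X$ by left translations is faithful and preserves the order. Let $|x|$ be the word length in $G_{n}$ with respect to the lifts. Choose an integer $d_{n}\geq 2$ such that the ball of radius $k$ in $G_{n}$ has $O(k^{d_{n}-2})$ elements. Define
$$\lambda(x)=\kappa_{n}\,(nd_{n}+1+|x|)^{-d_{n}}\qquad(x\in G_{n}),$$
where $\kappa_{n}$ is chosen so that the sum of $\lambda$ over $G_{n}$ is $2^{-n}$. Since $|s_{n}x|$ and $|x|$ differ by at most $1$,
$$\Big|\log\frac{\lambda(\tilde{s}x)}{\lambda(x)}\Big|\leq\frac{d_{n}}{nd_{n}+|x|}\qquad(x\in G_{n}).$$
The right hand side is at most $1/n$, and for fixed $n$ it tends to $0$ as $|x|\rightarrow\infty$. So the hypothesis of Lemma \ref{smooth} holds for the generators $\tilde{s}$. It is preserved by products and inverses, so it holds for all of $G$.
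\end{proof}

\begin{theorem}\label{main}
There is a finitely generated subgroup of $\Diff^{1}_{+}(S^{1})$ which is not exact. It can be chosen to be left-orderable, residually finite and supported in any given arc. In particular, neither $\Diff^{1}_{+}(S^{1})$ nor $\mathrm{Homeo}_{+}(S^{1})$ is exact.
\end{theorem}
\begin{proof}
Apply Theorem \ref{lift} to the group $\Gamma$ of Theorem \ref{res2}. By Lemma \ref{quot}, the resulting group $G$ is not exact. It is left-orderable, being a group of increasing homeomorphisms of an interval. Identify $[0,1]$ with a closed subarc of the given arc, and extend the elements of $G$ by the identity. The extensions are $C^{1}$, because the derivatives at the endpoints are equal to $1$. The last assertion follows, since exactness passes to subgroups.
\end{proof}

The regularity of this action cannot be improved to $C^{2}$. By a theorem of Plante and Thurston \cite{pt76}, a group of $C^{2}$ diffeomorphisms of $[0,1)$ with polynomial growth is abelian, whereas the groups $G_{n}$ above have polynomial growth and are not all abelian.

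\section{Applications to reduced crossed products}

Recall that a compact $\Lambda$-space is a \emph{$\Lambda$-boundary} if the weak* closure of the orbit of every probability measure contains all point masses. The universal one is the Furstenberg boundary $\partial_{F}\Lambda$. A group $\Lambda$ is \emph{$C^{*}$-simple} if $C^{*}_{r}(\Lambda)$ is simple. We use the following known results.

\begin{enumerate}
\item[(a)] Let $\Lambda$ be a countable group of homeomorphisms of a Hausdorff space. If for each nonempty open set $U$ the subgroup of elements supported in $U$ is non-amenable, then $\Lambda$ is $C^{*}$-simple \cite{lm18}.
\item[(b)] If $\Lambda$ is $C^{*}$-simple, then it acts freely on $\partial_{F}\Lambda$, and $C(X)\rtimes_{r}\Lambda$ is simple for every minimal compact $\Lambda$-space $X$ \cite{bkko17}.
\end{enumerate}

\begin{theorem}\label{cross}
There is a finitely generated $C^{*}$-simple group $\Lambda\leq\Diff^{1}_{+}(S^{1})$ such that:
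\begin{enumerate}
\item $S^{1}$ is a $\Lambda$-boundary,
\item $C(S^{1})\rtimes_{r}\Lambda$ is simple and not exact,
\item the action of $\Lambda$ on $\partial_{F}\Lambda$ is free and not amenable.
\end{enumerate}
\end{theorem}
\begin{proof}
Let $G$ be as in Theorem \ref{main}, supported in a proper closed arc. Let $\Lambda$ be generated by $G$ and by $\mathrm{PSL}_{2}(\Z)$, acting on $S^{1}=\mathbb{P}^{1}(\mathbb{R})$. The circle is a $\mathrm{PSL}_{2}(\Z)$-boundary, which gives (1). Moreover, $\mathrm{PSL}_{2}(\Z)$ can move any proper closed arc into any nonempty open set. So every nonempty open set supports a conjugate of $G$. Since $G$ is not exact, it is not amenable, and $\Lambda$ is $C^{*}$-simple by (a). Simplicity in (2) and freeness in (3) now follow from (b).

The crossed product contains $C^{*}_{r}(G)$, and exactness passes to $C^{*}$-subalgebras. Hence $C(S^{1})\rtimes_{r}\Lambda$ is not exact. Finally, $\Lambda$ is not exact, so it has no amenable action on a compact space \cite{o00}.
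\end{proof}

\begin{thebibliography}{99}

\bibitem{ad08} G. Arzhantseva and T. Delzant, \emph{Examples of random groups}, preprint, 2008.

\bibitem{bkko17} E. Breuillard, M. Kalantar, M. Kennedy and N. Ozawa, \emph{$C^{*}$-simplicity and the unique trace property for discrete groups}, Publ. Math. Inst. Hautes \'Etudes Sci. \textbf{126} (2017), 35--71.

\bibitem{bo08} N. P. Brown and N. Ozawa, \emph{$C^{*}$-algebras and finite-dimensional approximations}, Grad. Stud. Math. 88, Amer. Math. Soc., 2008.

\bibitem{dk92} G. Duchamp and D. Krob, \emph{The lower central series of the free partially commutative group}, Semigroup Forum \textbf{45} (1992), 385--394.

\bibitem{ff03} B. Farb and J. Franks, \emph{Groups of homeomorphisms of one-manifolds III: nilpotent subgroups}, Ergodic Theory Dynam. Systems \textbf{23} (2003), 1467--1484.

\bibitem{gs87} \'E. Ghys and V. Sergiescu, \emph{Sur un groupe remarquable de diff\'eomorphismes du cercle}, Comment. Math. Helv. \textbf{62} (1987), 185--239.

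\bibitem{gm93} R. I. Grigorchuk and A. Mach\`i, \emph{On a group of intermediate growth that acts on a line by homeomorphisms}, Math. Notes \textbf{53} (1993), 146--157.

\bibitem{g03} M. Gromov, \emph{Random walk in random groups}, Geom. Funct. Anal. \textbf{13} (2003), 73--146.

\bibitem{ghw05} E. Guentner, N. Higson and S. Weinberger, \emph{The Novikov conjecture for linear groups}, Publ. Math. Inst. Hautes \'Etudes Sci. \textbf{101} (2005), 243--268.

\bibitem{hw08} F. Haglund and D. T. Wise, \emph{Special cube complexes}, Geom. Funct. Anal. \textbf{17} (2008), 1551--1620.

\bibitem{h90} J. E. Humphreys, \emph{Reflection groups and Coxeter groups}, Cambridge Univ. Press, 1990.

\bibitem{kk17} M. Kalantar and M. Kennedy, \emph{Boundaries of reduced $C^{*}$-algebras of discrete groups}, J. Reine Angew. Math. \textbf{727} (2017), 247--267.

\bibitem{kmst} S.-h. Kim, N. Matte Bon, M. de la Salle and M. Triestino, \emph{Subexponential growth and $C^{1}$ actions on one-manifolds}, preprint, 2024.

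\bibitem{kw99} E. Kirchberg and S. Wassermann, \emph{Exact groups and continuous bundles of $C^{*}$-algebras}, Math. Ann. \textbf{315} (1999), 169--203.

\bibitem{lm18} A. Le Boudec and N. Matte Bon, \emph{Subgroup dynamics and $C^{*}$-simplicity of groups of homeomorphisms}, Ann. Sci. \'Ec. Norm. Sup\'er. (4) \textbf{51} (2018), 557--602.

\bibitem{n08} A. Navas, \emph{Growth of groups and diffeomorphisms of the interval}, Geom. Funct. Anal. \textbf{18} (2008), 988--1028.

\bibitem{os18} D. Osajda, \emph{Residually finite non-exact groups}, Geom. Funct. Anal. \textbf{28} (2018), 509--517.

\bibitem{os20} D. Osajda, \emph{Small cancellation labellings of some infinite graphs and applications}, Acta Math. \textbf{225} (2020), 159--191.

\bibitem{o00} N. Ozawa, \emph{Amenable actions and exactness for discrete groups}, C. R. Acad. Sci. Paris S\'er. I Math. \textbf{330} (2000), 691--695.

\bibitem{o06} N. Ozawa, \emph{Amenable actions and applications}, International Congress of Mathematicians, Vol. II, Eur. Math. Soc., 2006, 1563--1580.

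\bibitem{pt76} J. F. Plante and W. P. Thurston, \emph{Polynomial growth in holonomy groups of foliations}, Comment. Math. Helv. \textbf{51} (1976), 567--584.

\bibitem{s14} M. Sapir, \emph{A Higman embedding preserving asphericity}, J. Amer. Math. Soc. \textbf{27} (2014), 1--42.

\bibitem{w11} R. Willett, \emph{Property A and graphs with large girth}, J. Topol. Anal. \textbf{3} (2011), 377--384.

\bibitem{wi21} D. T. Wise, \emph{The structure of groups with a quasiconvex hierarchy}, Ann. of Math. Stud. 209, Princeton Univ. Press, 2021.

\bibitem{y00} G. Yu, \emph{The coarse Baum--Connes conjecture for spaces which admit a uniform embedding into Hilbert space}, Invent. Math. \textbf{139} (2000), 201--240.

\end{thebibliography}

\end{document}
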